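\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{defn}[lem]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[lem]{Remark}
\def\R{\mathbb{R}}
\def\L{\mathcal{L}}
\def\G{\mathcal{G}}
\def\U{\mathcal{U}}
\def\s{\mathbf{s}}
\def\ep{\varepsilon}
\def\GL{\mathrm{GL}}
\def\SL{\mathrm{SL}}
\def\Id{\mathrm{Id}}
\def\bol{\operatorname{bol}}
\def\var{\operatorname{var}}

\begin{document}
\title{Quasi-multiplicativity beyond fiber-bunching}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study H\"older $\GL_d(\R)$-cocycles over a mixing subshift of finite type, with no bunching assumption. We show that a generic cocycle is quasi-multiplicative on its regular orbit segments, and deduce that all of its singular value potentials have unique equilibrium states. Quasi-multiplicativity on all words can fail locally generically as soon as fiber-bunching fails. For every H\"older cocycle, each singular value potential has finitely many ergodic equilibrium states. For fiber-bunched cocycles, we weaken Park's typicality assumption and find the optimal bunching exponent under which irreducibility implies quasi-multiplicativity.
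\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Take finitely many invertible matrices and multiply them along words. The product along a concatenation $IJ$ can be much smaller in norm than the products along $I$ and $J$ would suggest. Feng \cite{Fen09} showed that if the matrices have no common invariant subspace, then this loss can be repaired by inserting a word of bounded length between $I$ and $J$.

The same question makes sense for a cocycle $A\colon\Sigma\to\GL_d(\R)$ over a mixing subshift of finite type $(\Sigma,f)$. Write $A^n(x)=A(f^{n-1}x)\cdots A(x)$, and $\|A(I)\|=\max_{x\in[I]}\|A^{|I|}(x)\|$ for an admissible word $I$. The cocycle is \emph{quasi-multiplicative} if there are $c>0$ and $k$ such that all admissible $I,J$ have a connecting word $K$ with
\begin{equation}\label{qm}
|K|\le k,\qquad IKJ\text{ admissible},\qquad \|A(IKJ)\|\ge c\,\|A(I)\|\,\|A(J)\|.
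\end{equation}
Several cocycles are \emph{simultaneously} quasi-multiplicative if one $K$ serves all of them. The main use of this property is in thermodynamic formalism. For $\s=(s_1,\dots,s_d)\in[0,\infty)^d$ let
\[
\varphi^\s(g)=\prod_{t=1}^d\|g^{\wedge t}\|^{s_t},\qquad \Phi^\s_A=\{\log\varphi^\s(A^n(\cdot))\}_{n\ge1}.
\]
We call $\Phi_A^\s$ a \emph{singular value potential}; Falconer's one-parameter family is included. If the exterior powers $A^{\wedge t}$ are simultaneously quasi-multiplicative, then each $\Phi^\s_A$ has a unique equilibrium state \cite{Fen11}.

Let $\theta$ be the constant defining the metric on $\Sigma$, and put $\bol(A)=\max_x\|A(x)\|\|A(x)^{-1}\|$. An $\alpha$-H\"older cocycle is \emph{fiber-bunched} if $\bol(A)\theta^\alpha<1$. Park \cite{Par20} proved that the exterior powers of a fiber-bunched cocycle are simultaneously quasi-multiplicative if the cocycle is typical in the sense of Bonatti and Viana \cite{BV04}, an open and dense condition. The work of Bochi and Garibaldi \cite{BG19} gives \eqref{qm} for irreducible cocycles that are strongly bunched; see \cite{BP21}. For $d\ge3$ this means $\bol(A)^3\theta^\alpha<1$, as explained in \cite{Bac26}. Butler and Park \cite{BP21} determined the equilibrium states of $\GL_2(\R)$-cocycles with H\"older holonomies. Finer properties of equilibrium states are obtained in \cite{MP22,MV25}. For locally constant cocycles, Feng and K\"aenm\"aki \cite{FK11} and Bochi and Morris \cite{BM18} proved that there are always finitely many ergodic equilibrium states.

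All of these results rely on holonomies. In this paper we ask whether fiber-bunching can be dropped from Park's theorem, and whether typicality can be replaced by irreducibility.

Without fiber-bunching, $A^n(x)$ can depend violently on the coordinates of $x$ outside $[0,n)$. We call an orbit segment $(x,n)$ \emph{$L$-regular} if this dependence decays exponentially with constant $L$ (Definition \ref{def:reg}). For a fiber-bunched cocycle all segments are regular, with a single $L$. The following theorem therefore contains the generic form of Park's result.

\begin{thmx}\label{A}
For every $L\ge1$ there is an open and dense set $\U_L\subset C^\alpha(\Sigma,\GL_d(\R))$ with the following property. Each $A\in\U_L$ has a neighborhood and constants $c>0$, $k\in\mathbb N$ such that, for $B$ in that neighborhood and $S\subset\{1,\dots,d\}$, if $(x,n)$ and $(y,n')$ are $L$-regular for all $B^{\wedge t}$, $t\in S$, then there are a word $K$ of length $k$ and a point $z\in[x_0\dots x_{n-1}Ky_0\dots y_{n'-1}]$ with
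\[
\|B^{n+k+n'}(z)^{\wedge t}\|\ge c\,\|B^n(x)^{\wedge t}\|\,\|B^{n'}(y)^{\wedge t}\|\qquad\text{for all }t\in S.
\]
\end{thmx}

Regular segments carry almost all of the weight in the partition sums. This lets us remove fiber-bunching from the uniqueness theorem.

\begin{thmx}\label{B}
\leavevmode
\begin{enumerate}
\item For $A$ in the residual set $\bigcap_{L\in\mathbb N}\U_L$, the potential $\Phi^\s_A$ has a unique equilibrium state $\mu_{A,\s}$ for every $\s\in[0,\infty)^d$.
\item For $0<\delta<1$ let $\Delta_\delta=(\{0\}\cup[\delta,1/\delta])^d$. There is an open and dense set $\mathcal O_\delta\subset C^\alpha(\Sigma,\GL_d(\R))$ such that $\mu_{A,\s}$ is unique and depends continuously on $(A,\s)\in\mathcal O_\delta\times\Delta_\delta$.
\end{enumerate}
\end{thmx}

Continuity of the pressure of Falconer's potentials was already known for all H\"older cocycles \cite{CPZ19}. Our next result needs no genericity either. As far as we know, it is new even for fiber-bunched cocycles when $d\ge3$.

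\begin{thmx}\label{C}
Let $A_i\colon\Sigma\to\GL_{d_i}(\R)$ be H\"older and $s_i>0$, for $1\le i\le\kappa$. Then the potential $\{\sum_is_i\log\|A_i^n\|\}_{n\ge1}$ has finitely many ergodic equilibrium states. In particular, this is true of every singular value potential of every H\"older cocycle.
\end{thmx}

In contrast with \cite{FK11,BM18}, their number cannot be bounded in terms of the dimension (Remark \ref{rem:many}).

We then return to fiber-bunched cocycles. Here the only possible obstacle is a subbundle invariant under unstable holonomies that lies inside one invariant under stable holonomies. We call such a pair an \emph{obstruction} (Definition \ref{def:obs}). Part (1) below contains Park's main theorem. Parts (2) and (3) lower the exponent $3$ of Bochi and Garibaldi to $2$, and show that $2$ is optimal.

\begin{thmx}\label{D}
\leavevmode
\begin{enumerate}
\item If a fiber-bunched cocycle $A$ has no $S$-obstruction, then the $A^{\wedge t}$, $t\in S$, are simultaneously quasi-multiplicative, with constants that are uniform near $A$. Typical cocycles have no $S$-obstruction for any $S$.
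\item If $A$ is irreducible and $\bol(A)^2\theta^\alpha<1$, then $A$ has no $\{1\}$-obstruction. Hence it is quasi-multiplicative.
\item If $b^2\theta^\alpha>1$, there is an irreducible fiber-bunched $\GL_3(\R)$-cocycle over the full $2$-shift with $\bol(A)<b$ that is not quasi-multiplicative.
\end{enumerate}
\end{thmx}

Finally, the restriction to regular segments in Theorem \ref{A} cannot be removed.

\begin{thmx}\label{E}
Over the full $2$-shift, let $A_0$ equal $\operatorname{diag}(\lambda,\lambda^{-1})$ on $[0]$ and the rotation by angle $1$ on $[1]$. If $\lambda^2\theta^\alpha>1$, then the quasi-multiplicative cocycles form a meager subset of a neighborhood of $A_0$ in $C^\alpha(\Sigma,\GL_2(\R))$.
\end{thmx}

For $1<\lambda^2<\theta^{-\alpha}$, the same $A_0$ is fiber-bunched and typical. So the bunching threshold in Park's theorem is sharp. We do not know whether a single open and dense set works for all $\s$ in Theorem \ref{B}, and we do not treat the borderline cases of equality in Theorems \ref{D} and \ref{E}.

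Section 2 fixes the setting, and Section 3 collects facts from thermodynamic formalism. Theorems \ref{A}, \ref{D} and \ref{E} are proved in Section 4, Theorem \ref{B} in Section 5, and Theorem \ref{C} in Section 6.

\section{Preliminaries}

\subsection{Symbolic dynamics}
Throughout, $(\Sigma,f)$ is a two-sided mixing subshift of finite type with more than one point. The distance between $x$ and $y$ is $\theta^k$, where $k$ is the largest integer such that $x_i=y_i$ for $|i|<k$. Let $\L(n)$ be the set of admissible words of length $n$, and let $[I]$ be the cylinder of points that read $I$ from coordinate $0$. We write $x_{[a,b)}$ for the word $x_a\dots x_{b-1}$. We also write $x=x^-.x^+$, where $x^-$ consists of the negative coordinates. Covectors are row vectors, and $C,c$ are positive constants that may change from line to line.

\subsection{Holonomies and obstructions}
A fiber-bunched cocycle has holonomies
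\[
H^s_{x,y}=\lim_{n\to\infty}A^n(y)^{-1}A^n(x),\qquad H^u_{x,y}=\lim_{n\to-\infty}A^n(y)^{-1}A^n(x),
\]
defined when $x,y$ lie in one stable, respectively unstable, set. They satisfy $H_{y,z}H_{x,y}=H_{x,z}$ and $A^n(y)H_{x,y}=H_{f^nx,f^ny}A^n(x)$. If $m\ge0$ and $x,y$ agree on $(-\infty,m)$, then $\|H^u_{x,y}-\Id\|\le C\theta^{\alpha m}$, and on such pairs $H^u_{x,y}$ is continuous in $(x,y,A)$. The symmetric statements hold for $H^s$; see \cite{BV04,BG19}. It follows that $\|A^n(x)^{\wedge t}\|$ varies by a bounded factor on each cylinder of length $n$.

The cocycle is \emph{irreducible} if no continuous subbundle other than $0$ and $\R^d$ is invariant under $A$, $H^s$ and $H^u$. It is \emph{typical} if there are a periodic point $p$ and a homoclinic point $z$ of $p$ such that, for every $t$, the matrix $A^{\mathrm{per}(p)}(p)^{\wedge t}$ has eigenvalues of distinct moduli, and $(H^s_{z,p}H^u_{p,z})^{\wedge t}$ has no zero entry in the corresponding eigenbasis.

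\begin{defn}\label{def:obs}
For nonempty $S\subset\{1,\dots,d\}$, let matrices act in the natural way on $E_S=\bigotimes_{t\in S}(\R^d)^{\wedge t}$. An \emph{$S$-obstruction} is a pair of continuous $A$-invariant subbundles $V\subset W$ of $\Sigma\times E_S$ such that
\begin{enumerate}
\item $V$ is $H^u$-invariant, and each fiber of $V$ contains a nonzero pure tensor;
\item $W$ is $H^s$-invariant, and each fiber of $W$ is annihilated by a nonzero pure tensor of covectors.
\end{enumerate}
For $S=\{1\}$, the conditions on tensors just say that $V\ne0$ and $W\ne\R^d$.
\end{defn}

\subsection{Regular orbit segments}
\begin{defn}\label{def:reg}
The segment $(x,n)$ is \emph{$L$-regular} for a cocycle $B$ if the following hold for all $m\ge0$ and $0\le N\le n$. If $z$ agrees with $x$ on $(-\infty,n+m)$, then
\begin{equation}\label{right}
\big\|B^N(f^{n-N}z)\big(B^{n-N}(z)-B^{n-N}(x)\big)\big\|\le Le^{-(N+m)/L}\|B^n(x)\|.
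\end{equation}
If $z$ agrees with $x$ on $[-m,\infty)$, then
\begin{equation}\label{left}
\big\|\big(B^{n-N}(f^Nz)-B^{n-N}(f^Nx)\big)B^N(z)\big\|\le Le^{-(N+m)/L}\|B^n(x)\|.
\end{equation}
\end{defn}

\begin{lem}\label{lem:reg}
\leavevmode
\begin{enumerate}
\item If $A$ is fiber-bunched, there is $L$ such that every segment is $L$-regular for every $A^{\wedge t}$.
\item Let $B$ be $\alpha$-H\"older and $\rho=\theta^{-\alpha/2}$. Suppose that for $1\le j\le n$
\begin{equation}\label{nocancel}
\max\big\{\|B^{n-j}(x)\|\,\|B(x_{[n-j,n)})\|,\ \|B(x_{[0,j)})\|\,\|B^{n-j}(f^jx)\|\big\}\le D\rho^j\|B^n(x)\|.
\end{equation}
Then $(x,n)$ is $L$-regular, where $L$ depends only on $D$ and a bound on the H\"older norms of $B^{\pm1}$.
\end{enumerate}
\end{lem}

\begin{proof}
By symmetry we only check \eqref{right}.

(1) Equivariance gives $A^N(f^{n-N}z)A^{n-N}(x)=gA^n(z)H^u_{x,z}$, where $g$ is the conjugate of $H^u_{f^{n-N}z,f^{n-N}x}$ by $A^N(f^{n-N}z)$. Both $g$ and $H^u_{x,z}$ are within $C(\bol(A)\theta^\alpha)^N\theta^{\alpha m}$ of the identity. Now take exterior powers, and use $\|A^n(z)^{\wedge t}\|\le C\|A^n(x)^{\wedge t}\|$.

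(2) The matrix in \eqref{right} is the telescoping sum
\[
\sum_{j=N+1}^{n}B^{j-1}(f^{n-j+1}z)\big(B(f^{n-j}z)-B(f^{n-j}x)\big)B^{n-j}(x).
\]
In the $j$-th term, the first factor has norm at most $C\|B(x_{[n-j,n)})\|$ and the second at most $C\theta^{\alpha(j+m)}$. So the term is at most $CD\theta^{\alpha m+\alpha j/2}\|B^n(x)\|$.
\end{proof}

\section{Thermodynamic formalism}

Let $\{\psi_n\}$ be positive continuous functions on $\Sigma$ with $\psi_{n+m}\le\psi_n\cdot\psi_m\circ f^n$. Put $Z_n=\sum_{I\in\L(n)}\max_{[I]}\psi_n$. The \emph{pressure} is $P=\lim\frac1n\log Z_n=\inf\frac1n\log Z_n$. The variational principle of Cao, Feng and Huang \cite{CFH08} states that
\[
P=\sup_\mu\Big(h(\mu)+\inf_n\frac1n\int\log\psi_n\,d\mu\Big),
\]
where $\mu$ ranges over invariant probability measures. The maximizers are the \emph{equilibrium states}. Both terms are upper semi-continuous in $\mu$ and respect the ergodic decomposition. Hence equilibrium states exist, and almost all of their ergodic components are equilibrium states.

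Let $\lambda(B,\mu)$ be the top Lyapunov exponent. Let $\Omega\supset\Sigma$ be the full shift on the same alphabet. For a matrix function $B$ on $\Omega$, we write $\|B(I)\|_\Omega$ for the maximum of $\|B^{|I|}\|$ over the cylinder of $I$ in $\Omega$.

\begin{lem}\label{lem:cyl}
Let $B$ be a continuous matrix function on $\Omega$, invertible on $\Sigma$, and let $\nu$ be ergodic on $\Sigma$. For $\nu$-a.e.\ $z$ and all $a<b$,
\[
\log\|B(z_{[a,b)})\|_\Omega\le(b-a)\lambda(B,\nu)+o(|a|+|b|).
\]
\end{lem}

\begin{proof}
Fix $N$, and let $F\ge\frac1N\log\|B^N\|$ be continuous on $\Omega$, with equality on $\Sigma$. Let $z'\in\Omega$ agree with $z$ on $[a,b)$. Cutting into blocks of length $N$ and averaging over the $N$ offsets gives $\log\|B^{b-a}(f^az')\|\le\sum_{a\le j<b}F(f^jz')+C_N$. By uniform continuity, replacing $z'$ by $z$ changes the sum by $o(b-a)$. Apply Birkhoff's theorem to $f$ and $f^{-1}$, and let $N\to\infty$.
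\end{proof}

By the variational principle, we may therefore replace $\|B^n(x)\|$ by $\|B(x_{[0,n)})\|$ in any factor of a potential without changing the pressure.

\begin{lem}\label{lem:sep}
Let $\nu\ne\nu'$ be ergodic and $\eta>0$. There are $m_0$ and sets $E,E'$ with $\nu(E),\nu'(E')>1-\eta$ such that $z_{[-j,0)}\ne z'_{[0,j)}$ for all $z\in E$, $z'\in E'$ and $j\ge m_0$.
\end{lem}

\begin{proof}
Apply the theorems of Birkhoff and Egorov to the frequency of a word to which $\nu$ and $\nu'$ give different measures.
\end{proof}

\section{Quasi-multiplicativity}

\subsection{Proof of Theorem \ref{A}}
Let $\U_L$ be the set of cocycles that have a neighborhood on which the conclusion holds with common constants. This set is open. To prove that it is dense, we perturb a given $A$ at random on many small cylinders. Write $B_t=B^{\wedge t}$, and let $M\ge2$ bound $\|B_t^{\pm1}\|$ for all $t$ and all $B$ near $A$.

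\medskip\noindent\textbf{Step 1.} We construct many words that cannot overlap.

Fix a letter $a$. There are distinct admissible words $U,V$ with $|U|\le|V|$, each of which begins with $a$, contains no other $a$, and may be followed by $a$. For $r\ge2$, call
\[
U^rVX_1\cdots X_r,\qquad X_i\in\{UVV,\,VUV\},
\]
the \emph{markers}. There are $2^r$ of them. They have a common length $\ell$, comparable to $r$, and common first and last letters.

No nonempty proper suffix of a marker is a prefix of a marker. Indeed, such a suffix would begin with $a$, so it would be a string of blocks $U,V$ ending in $V$. As $|V|\ge|U|$, these would be the initial blocks of the second marker, so the suffix would begin with the blocks $U^rV$. But these occur in a marker only at its start.

\medskip\noindent\textbf{Step 2.} There are constants $c,C,D$ with the following property. For $0<\delta\le1$, there is a set $G_\delta\subset\SL_d(\R)$ of at most $C$ matrices, each within $C\delta$ of $\Id$, such that for any vectors $v_t$ and covectors $w_t$ on $(\R^d)^{\wedge t}$ some $g\in G_\delta$ satisfies
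\begin{equation}\label{grid}
|w_tg^{\wedge t}v_t|\ge c\,\delta^D\|w_t\|\|v_t\|\qquad\text{for all }1\le t\le d.
\end{equation}

To see this, let $g\colon\R^q\to\SL_d(\R)$ be a surjective polynomial map with $g(0)=\Id$, given by a product of elementary matrices. For unit $v_t,w_t$, consider the polynomial $\xi\mapsto\prod_tw_tg(\xi)^{\wedge t}v_t$. Its degree is at most some $D$. It is nonzero, because each $(\R^d)^{\wedge t}$ is irreducible under $\SL_d(\R)$. By compactness, its largest coefficient is bounded below. So its absolute value is at least $c\delta^D$ at some point of the grid $\{0,\delta,\dots,D\delta\}^q$. Each factor is bounded above there, and we take $G_\delta$ to be the image of the grid.

\medskip\noindent\textbf{Step 3.} Fix $m\ge1$ with $Le^{-m/L}\le1/4$. For each pair of letters, fix a word joining them, of a common length $\tau$. Put $k=2m+2\tau+\ell$ and $N=\ell^3$. For $x,y\in\Sigma$ and a marker $W$, let $z=z(x,W,y)$ be the point that agrees with $x$ on $(-\infty,m)$, then reads a joining word, $W$, and another joining word, and is such that $f^kz$ agrees with $y$ on $[-m,\infty)$.

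\smallskip\noindent\emph{Claim.} For large $\ell$ there is $B$ with $\|B-A\|_{C^\alpha}=O(\theta^{\alpha\ell})$ and the following property. For all $x,y\in\Sigma$, all $0\le N_1,N_2\le N$ and all unit $v_t,w_t$, there is a marker $W$ such that for every $t$
\begin{equation}\label{trans}
\big|w_tB_t^{N_1+k+N_2}(f^{-N_1}z)v_t\big|>e^{-\ell^2}\,\big\|B_t^{N_1}(f^{-N_1}z)v_t\big\|\,\big\|w_tB_t^{N_2}(f^kz)\big\|.
\end{equation}

Let $\delta=\theta^{2\alpha\ell}$, and choose $g_W\in G_\delta$ uniformly and independently for each marker $W$. Put $B=Ag_W$ on $[W]$, and $B=A$ elsewhere. Then $\|B-A\|_{C^\alpha}=O(\delta\theta^{-\alpha\ell})$.

Fix the data $(x,y,N_1,N_2,v_t,w_t)$. Consider the occurrences of markers in $z$ that start in $[-N,k+N)$, other than the central $W$. By Step 1, they lie in the part of $z$ that does not depend on $W$. So they form a set $\mathcal W_0$ of at most $2N+k$ markers, independent of $W$. Condition on the matrices attached to $\mathcal W_0$. For $W\notin\mathcal W_0$, the right side of \eqref{trans} is then determined. The left side is $|w'_tg_W^{\wedge t}v'_t|$, where $v'_t,w'_t$ are also determined, and $\|w_t'\|\|v_t'\|$ is at least $M^{-k}$ times the product of the two norms on the right.

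For large $\ell$ we have $c\delta^DM^{-k}>2e^{-\ell^2}$. By \eqref{grid}, each $W\notin\mathcal W_0$ satisfies \eqref{trans} for all $t$, with $2e^{-\ell^2}$ in place of $e^{-\ell^2}$, with probability at least $1/C$. These events are independent. So all markers fail with probability at most $(1-1/C)^{2^r-2N-k}\le\exp(-c2^r)$.

Now take a net of data in which $x,y$ are prescribed on $[-\ell^4,\ell^4]$ and the vectors are prescribed to within $e^{-\ell^4}$. It has $\exp(O(\ell^4))$ elements. Hence some $B$ succeeds on the whole net. Moving from arbitrary data to the nearest element of the net changes each term of \eqref{trans} by at most $M^{O(\ell^3)}e^{-c\ell^4}$, whereas the two norms are at least $M^{-N}$. This proves the claim.

\medskip\noindent\textbf{Step 4.} By compactness of the space of data, the property in the claim persists on a neighborhood of $B$. We show that it implies the conclusion of the theorem, provided that $\ell$ is so large that $\ep:=Le^{-N/L}\le M^{-k}e^{-\ell^2}/24$.

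Let $(x,n)$ and $(y,n')$ be regular for $B_t$, $t\in S$. Choose unit vectors $a_t$ and unit covectors $a'_t$ with $\|B^n_t(x)a_t\|=\|B_t^n(x)\|$ and $\|a_t'B_t^{n'}(y)\|=\|B_t^{n'}(y)\|$. Let $N_1=\min(n,N)$, $N_2=\min(n',N)$ and
\[
v_t=\frac{B_t^{n-N_1}(x)a_t}{\|B^n_t(x)\|},\qquad w_t=\frac{a'_tB_t^{n'-N_2}(f^{N_2}y)}{\|B_t^{n'}(y)\|}.
\]
Since \eqref{trans} is homogeneous, it holds for these vectors with some $z=z(f^nx,W,y)$. Compare
\[
u=\frac{B_t^n(f^{-n}z)a_t}{\|B^n_t(x)\|}\qquad\text{and}\qquad \bar u=B_t^{N_1}(f^{-N_1}z)v_t.
\]
For $t\in S$, inequality \eqref{right} with $N=0$ gives $\frac34\le\|u\|\le\frac54$. It also gives $\|u-\bar u\|\le\ep$; this difference is zero if $n\le N$. By \eqref{left}, the same bounds hold for $\omega=a_t'B_t^{n'}(f^kz)/\|B_t^{n'}(y)\|$ and $\bar\omega=w_tB_t^{N_2}(f^kz)$. Therefore
\[
|\omega B^k_t(z)u|\ge|\bar\omega B_t^k(z)\bar u|-3M^k\ep\ge\tfrac14e^{-\ell^2}-3M^k\ep\ge\tfrac18e^{-\ell^2}.
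\]
The point $f^{-n}z$ has the required property, with $c=e^{-\ell^2}/8$. Thus $B\in\U_L$, and $\U_L$ is dense. \qed

\begin{rem}
The perturbation takes values in $\SL_d(\R)$ and depends only on future coordinates. So Theorems \ref{A} and \ref{B} also hold for $\SL_d(\R)$-cocycles and for cocycles over one-sided shifts.
\end{rem}

\subsection{Proof of Theorem \ref{D} (1) and (2)}
The construction of subbundles below follows the approach of \cite{BG19}. We use the following consequence of mixing, and its time reversal.
\begin{itemize}
\item[($*$)] A nonempty closed forward invariant set that contains, with each point, all points with the same past is equal to $\Sigma$.
\end{itemize}

\begin{proof}[Proof of (1)]
For $x,y\in\Sigma$ and a possibly empty word $K$, let $z=x^-.Ky^+$ and
\[
\Theta(x,K,y)=H^s_{f^{|K|}z,y}A^{|K|}(z)H^u_{x,z}.
\]
We set $\Theta=0$ if $z\notin\Sigma$.

Suppose first that for all $x,y$ and all unit $v_t,w_t$ there is $K$ with $w_t\Theta(x,K,y)^{\wedge t}v_t\ne0$ for every $t\in S$. By compactness, finitely many words $K$ suffice, and these numbers can be kept at least $c$ in absolute value, for all cocycles near $A$. Given $I$ and $J$, take $x\in f^{|I|}[I]$ and $y\in[J]$. Up to bounded holonomies on both sides,
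\[
A^{|IKJ|}(f^{-|I|}z)\quad\text{equals}\quad A^{|J|}(y)\,\Theta(x,K,y)\,A^{|I|}(f^{-|I|}x).
\]
Taking for $v_t$ and $w_t$ the top singular directions of the exterior powers of the two outer factors, we obtain \eqref{qm} for all $A^{\wedge t}$, $t\in S$.

Otherwise there are $x_*,y_*$ and nonzero pure tensors $v_*,w_*$ with $w_*\Theta(x_*,K,y_*)v_*=0$ for all $K$. Define
\[
V(x)=\{v\in E_S: w_*\Theta(x,K,y_*)v=0\text{ for all }K\}.
\]
This family has closed graph. It is invariant under $H^u$ between points with the same past. Moreover $A(x)V(x)\subset V(fx)$, because $\Theta(fx,K,y)A(x)=\Theta(x,x_0K,y)$. Apply ($*$) to the set where $\dim V$ is maximal, and to the set where $V$ contains a nonzero pure tensor. We find that $V$ is a continuous invariant subbundle satisfying (1) of Definition \ref{def:obs}. In the same way, the spaces
\[
W^\circ(y)=\{w\in E_S^*: w\Theta(x,K,y)V(x)=0\text{ for all }x,K\},
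\]
which contain $w_*$ at $y_*$, are the annihilators of a subbundle $W$ satisfying (2). Taking $x=y$ and $K$ empty shows that $V\subset W$. So $A$ has an $S$-obstruction.

Finally, suppose that a typical cocycle has an obstruction. The powers of $A^{\mathrm{per}(p)}(p)$ move a pure tensor in $V(p)$ projectively towards a product $v$ of eigenvectors, so $v\in V(p)$. Likewise, a product $w$ of eigencovectors annihilates $W(p)$. But $H^s_{z,p}H^u_{p,z}V(p)\subset W(p)$. So $wH^s_{z,p}H^u_{p,z}v=0$, which contradicts typicality.
\end{proof}

\begin{proof}[Proof of (2)]
Let $(V,W)$ be a $\{1\}$-obstruction. Replace $W(z)$ by the span of the spaces $H^s_{z',z}V(z')$, with $z'$ in the stable set of $z$. This makes $W$ smaller, and keeps it invariant under $A$ and $H^s$. Each spanning vector extends to a continuous local section, by changing $z'$ and $z$ in their common tail. So $\dim W$ is lower semi-continuous. By ($*$) it is constant, and $W$ is continuous. By compactness there is $r$ such that each $W(z)$ has a uniformly independent basis of unit vectors $H^s_{z_i,z}v_i$, where $v_i\in V(z_i)$ and $z_i$ agrees with $z$ on $[r,\infty)$.

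We show that $W$ is $H^u$-invariant, which contradicts irreducibility. Let $x,\tilde x$ have the same past, let $m>r$, and take such a basis at $z=f^{-2m}x$. Put
\[
p=f^{-m}x,\qquad\tilde p=f^{-m}\tilde x,\qquad p_i=f^mz_i,\qquad\tilde p_i=p_i^-.\tilde p^+.
\]
All four holonomies along the rectangle $p,p_i,\tilde p_i,\tilde p$ are $\Id+O(\theta^{\alpha m})$. The vectors $e_i=H^s_{p_i,p}A^m(z_i)v_i=A^m(z)H^s_{z_i,z}v_i$ form a basis of $W(p)$. Since $V$ is $H^u$-invariant,
\[
\tilde e_i=H^u_{\tilde p,p}H^s_{\tilde p_i,\tilde p}H^u_{p_i,\tilde p_i}A^m(z_i)v_i\in H^u_{\tilde p,p}W(\tilde p),\qquad\|\tilde e_i-e_i\|\le C\theta^{\alpha m}\|e_i\|.
\]
For any coefficients $c_i$ we have $\sum|c_i|\|e_i\|\le C\bol(A)^m\|\sum c_ie_i\|$. So each unit vector of $W(p)$ is within $C(\bol(A)\theta^\alpha)^m$ of $H^u_{\tilde p,p}W(\tilde p)$. Applying $A^m(p)$, each unit vector of $W(x)$ is within $C(\bol(A)^2\theta^\alpha)^m$ of $H^u_{\tilde x,x}W(\tilde x)$. Let $m\to\infty$.
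\end{proof}

\subsection{Proof of Theorem \ref{D} (3)}
We construct an obstruction in which $V$ is spanned by $(1,p,r)^{\mathsf T}$ and $W$ is the kernel of $(r',q,1)$. The inclusion $V\subset W$ then reads $r+r'+pq=0$. The functions will be $\alpha$-H\"older in one direction and only $\alpha/2$-H\"older in the other.

Let $\tau=\theta^{\alpha/2}$. For a function $F$ on $\Sigma=\{0,1\}^{\mathbb Z}$, let $\var^u_kF$ be the supremum of $|F(x)-F(y)|$ over pairs that agree on $(-\infty,k)$. Define $\var^s_kF$ in the same way with $(-k,\infty)$. Let $\mathcal P(\delta)$ be the set of $F$ with
\[
|F|\le\delta\tau/2,\qquad\var^u_kF\le\delta\tau^{2k},\qquad\var^s_kF\le\delta\tau^k\qquad(k\ge0).
\]
Define $\mathcal Q(\delta)$ by exchanging $u$ and $s$. Both sets are convex and compact in $C(\Sigma)$.

\medskip\noindent\textbf{Step 1.} For $p\in\mathcal P(\delta)$ and $q\in\mathcal Q(\delta)$ we find $r\in\mathcal P(C\delta^2)$ and $r'\in\mathcal Q(C\delta^2)$, depending continuously on $(p,q)$, with $r+r'+pq=0$. This is a symbolic version of Bony's paraproduct \cite{Bon81}.

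Let $p_k(x)$ be the value of $p$ after the coordinates $\le-k$ of $x$ are set to $0$. Let $q_k(x)$ be the value of $q$ after the coordinates $\ge k$ are set to $0$. Then $|p-p_k|,|q-q_k|\le\delta\tau^k$. Put
\begin{align*}
r&=-pq_0-\sum_{k\ge0}(p-p_k)(q_{k+1}-q_k),\\
r'&=-\sum_{k\ge0}p_k(q_{k+1}-q_k)=-p_0(q-q_0)-\sum_{k\ge0}(p_{k+1}-p_k)(q-q_{k+1}).
\end{align*}
Then $r+r'=-pq$. To bound $\var^u_mr$, note that $\var^u_mq_k=0$ for $k\le m$. Hence the terms with $k<m$ contribute $O(\delta^2\tau^{2m}\tau^k)$ each, while those with $k\ge m$ have size $O(\delta^2\tau^{2k})$. So $\var_m^ur=O(\delta^2\tau^{2m})$. The $k$-th term contributes $O(\delta^2\tau^m\tau^k)$ to $\var^s_mr$. The second formula for $r'$ gives the symmetric bounds.

\medskip\noindent\textbf{Step 2.} Choose $\tau^2<\kappa<\tau$ and $\eta>0$ with $(1+\eta)/\kappa<\min(b,\theta^{-\alpha})$. Let $(a,a')$ be $(1+\eta,1)$ on $[0]$ and $(1,1+\eta)$ on $[1]$. For small $\ep>0$ let $e(x)=\ep x_0$. We look for a cocycle
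\[
A=\begin{pmatrix}a&0&e\\ e&\kappa&0\\ h&e&a'\end{pmatrix}.
\]
Put $\mu=a+er$ and $\mu'=a'+e\,(r'\circ f)$, and consider the equations
\begin{equation}\label{fixed}
p=\frac{e+\kappa p}{\mu}\circ f^{-1},\qquad q=\frac{e+\kappa\,(q\circ f)}{\mu'}.
\end{equation}

Let $\delta=K\ep$, where $K$ is a constant with $1+\kappa K\tau/2<K\tau/2$. For small $\ep$, the right sides of \eqref{fixed} map $\mathcal P(\delta)\times\mathcal Q(\delta)$ into itself. Indeed, the sup bounds follow from the choice of $K$, and they imply the bounds on $\var^s_0,\var^s_1$ for $p$ and on $\var_0^u,\var^s_0$ for $q$. In the remaining bounds, $a,a',e$ take the same values at the two points compared. There, the quotient multiplies the bound on the variation by $\kappa+O(\ep^2)<\tau$, and the shift costs at most a factor $\tau^{-1}$. By Schauder's theorem, \eqref{fixed} has a solution.

Let $v=(1,p,r)^{\mathsf T}$ and $w=(r',q,1)$, so that $wv=0$. Define
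\[
h=\mu\,(r\circ f)-ep-a'r.
\]
Then $Av=\mu\,(v\circ f)$. The covector $(w\circ f)A-\mu'w$ annihilates $v$, and its last two entries vanish. So it is zero. Its first entry gives a second formula,
\[
h=\mu'r'-a\,(r'\circ f)-e\,(q\circ f).
\]
The first formula shows that $h=O(\ep^2)$ and $\var^u_kh=O(\ep^2\tau^{2k})$. The second shows that $\var^s_kh=O(\ep^2\tau^{2k})$. Thus $\|h\|_{C^\alpha}=O(\ep^2)$. For small $\ep$, the cocycle $A$ is $\alpha$-H\"older and fiber-bunched, with $\bol(A)<b$.

\medskip\noindent\textbf{Step 3.} At the fixed point $o=0^\infty$ the functions $p,q,r,r',h$ vanish, so $A(o)=\operatorname{diag}(1+\eta,\kappa,1)$. Let $z$ have a single $1$, at coordinate $0$. For $j\ne0$ we have $A(f^jz)=A(o)+O(\ep^2\theta^{\alpha|j|})$. By fiber-bunching,
\[
A(o)H^s_{z,o}H^u_{o,z}=A(z)+O(\ep^2).
\]
The entries $(2,1)$, $(3,2)$ and $(1,3)$ of this matrix are nonzero, so it preserves no proper nonzero coordinate subspace. The fiber at $o$ of a subbundle invariant under $A,H^s,H^u$ would be a coordinate subspace preserved by it. Hence $A$ is irreducible.

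In the continuous frame $v$, $(0,1,-q)^{\mathsf T}$, $(0,0,1)^{\mathsf T}$, the cocycle is upper triangular, with diagonal $(a,\kappa,a')+O(\ep)$. An entry of a product of length $n$ is therefore a sum over $O(n^2)$ paths of indices that never increase with time. The factor $1+\eta$ is gained at index $1$ on the letter $0$, and at index $3$ on the letter $1$. No path gains it in both long blocks of $0^nK1^n$. So, for $|K|\le k$,
\[
\|A(0^nK1^n)\|\le C_kn^2(1+\eta)^n(1+C\ep)^{2n}.
\]
On the other hand, $\|A(0^n)\|$ and $\|A(1^n)\|$ are at least $(1+\eta-C\ep)^n$. For small $\ep$, \eqref{qm} fails. \qed

\subsection{Proof of Theorem \ref{E}}
For fixed $c,k$, the cocycles satisfying \eqref{qm} form a closed set. So it is enough to perturb any $A$ near $A_0$ so that \eqref{qm} fails for these $c,k$. A H\"older scalar factor only affects the value of $c$. We may thus divide by $\sqrt{\det A}$ and work in $\SL_2(\R)$. Let $R_\phi$ be the rotation by $\phi$. The perturbations consist of rotations on subsets of $[1]$. They exploit the sensitivity of non-bunched products to remote coordinates, as do those of Bocker and Viana \cite{BoV17}.

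\medskip\noindent\textbf{Step 1.} We record two facts. Their constants depend only on a small neighborhood of $A_0$.

First, consider the cocycle equal to $A$ on $[0]$ and to $\operatorname{diag}(\lambda,\lambda^{-1})$ on $[1]$. Since $\lambda^{-2}<\theta^\alpha$, the graph transform contracts in the $\alpha$-H\"older norm. So this cocycle has invariant directions spanned by $\alpha$-H\"older unit vectors $u(x),s(x)$, close to the coordinate axes. Per step, it expands $s$ by at most $\kappa$ times as much as $u$, where $\kappa<\theta^\alpha$. These directions describe $A$ along runs of $0$'s, and they are unaffected by our perturbations.

Second, products along runs of $1$'s are uniformly bounded. Indeed, the matrix at $1^\infty$ is uniformly elliptic, and the deviations from it along a run are uniformly summable.

\medskip\noindent\textbf{Step 2.} Fix a small $\ep>0$. Let $B$ be a cocycle and $I$ a word of length $n$. We say that $(B,I)$ has \emph{gain} $\Gamma$ if, for every $x=0^\infty.Iy$, there are angles $\phi_j$ with $|\phi_j|\le\ep\theta^{\alpha(n-j)}$, which vanish unless $I$ reads $10$ from position $j$, such that
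\begin{equation}\label{gain}
\|R_{\phi_{n-1}}B(f^{n-1}x)\cdots R_{\phi_0}B(x)u(x)\|\ge\Gamma\,\|B^n(x)u(x)\|.
\end{equation}
The pair $(A,1)$ has gain $1$. We claim that if $(B,I)$ has gain $\Gamma$, then there are $B'$ arbitrarily close to $B$ and $I'=1^l0^mI$ with $m>n$ such that $(B',I')$ has gain $(1+c_1\ep)\Gamma$. Here $c_1>0$ is a uniform constant.

Let $B_\sigma=R_\sigma B$ at the points that read $1^{n+1}$ on $[-n,0]$, and $B_\sigma=B$ elsewhere. Here $0\le\sigma\le\sigma_0$, with $\sigma_0$ as small as we please. For $x=0^\infty.I'y$, write
\[
v=B_\sigma^l(x)u(x)=\xi(y)\,u(f^lx)+\zeta(y)\,s(f^lx).
\]
By Step 1, $\|v\|$ is comparable to $1$, and the argument of $v$ has derivative at least $c(l-n)$ in $\sigma$. Fix $l$ with $c(l-n)\sigma_0>\pi$. For each $m$ we can then choose $\sigma$ so that $\xi(0^\infty)=0$. Put $B'=B_\sigma$ and $\delta=\theta^{\alpha(m+n+1)}$.

As $y$ varies, $x$ changes only from coordinate $l+m+n$ on. Telescoping and Step 1 give $|\xi(y)|\le C\delta$. So, for large $m$, the vector $v$ is nearly parallel to $s(f^lx)$. Rotating $v$ by one of the allowed angles $\phi_{l-1}=\pm\ep\delta$ therefore replaces $\xi$ by a coefficient $\xi'$ with $|\xi'|\ge|\xi|+c\ep\delta$.

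After the block $0^m$, and up to a common scalar, the two vectors are $\xi u+O(\kappa^m)$ and $\xi'u+O(\kappa^m)$. Note that $\kappa^m=o(\delta)$ as $m\to\infty$. Along the final block $I$ we have $B'=B$, and $f^{l+m}x\to0^\infty.Iy$ uniformly. Using there the angles given for $(B,I)$, we find that the ratio of the two norms in \eqref{gain} for $(B',I')$ is at least
\[
(\Gamma-o(1))\,\frac{|\xi|+c\ep\delta-o(\delta)}{|\xi|+o(\delta)}\ge\Gamma\,(1+c\ep/C)-o(1).
\]
This proves the claim. Iterating, we obtain $B$ arbitrarily close to $A$ and a word $I$ with arbitrarily large gain $\Gamma$. The word $I$ begins and ends with $1$, and its runs of $0$'s have distinct lengths.

\medskip\noindent\textbf{Step 3.} Choose $\ell$ with $2^\ell>k+1$. Apply Step 2 with $\ep\theta^{-\alpha(k+\ell)}$ small. Let $F(y)=\|B^n(x)u(x)\|$ for $x=0^\infty.Iy$. Let $y^*$ maximize $F$, and let $\phi_j$ be the angles for $y^*$. Choose a word $J$ of length $\ell$ that does not occur in $y^*$ at any of the positions $0,\dots,k$.

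For each $j$ from which $I$ reads $10$, let $Y_j$ be the cylinder of the word $I_{[j,n)}\,y^*_{[0,k+\ell)}$. These cylinders are disjoint, since the runs of $0$'s have distinct lengths. Put $\tilde B=R_{\phi_j}B$ on $Y_j$, and $\tilde B=B$ elsewhere. Then $\|\tilde B-B\|_{C^\alpha}=O(\ep\theta^{-\alpha(k+\ell)})$.

Let $\Lambda$ be the top eigenvalue of $A(0^\infty)$. Along $0^r$, the vector $u$ is expanded by a factor uniformly comparable to $\Lambda^r$. By \eqref{gain},
\[
\|\tilde B(0^rI)\|\ge C^{-1}\Lambda^r\,\Gamma F(y^*).
\]
Now let $z\in[0^rIKJ]$ with $|K|\le k$. By the choice of $J$, the orbit of $z$ misses every $Y_j$ during the block $0^rI$, except possibly at the last letter. A rotation at the last letter does not change the norm. Hence, for large $r$,
\[
\|\tilde B^{r+n}(z)\|=\|B^{r+n}(z)\|\le C\Lambda^rF(y^*),
\]
because $B^r(z)$ is asymptotically of rank one, with image $u(f^rz)$. Here $C$ does not depend on $I$. We conclude that
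\[
\|\tilde B(0^rIKJ)\|\le C^{k+2}\,\Gamma^{-1}\|\tilde B(0^rI)\|\,\|\tilde B(J)\|.
\]
For large $\Gamma$ this contradicts \eqref{qm}. \qed

\section{Uniqueness and continuity of equilibrium states}

As in the work of Bowen \cite{Bow74} and of Climenhaga and Thompson \cite{CT16}, the main point is a uniform bound on partition sums. We obtain it by gluing regular segments only. Put $\Phi(I)=\max_{x\in[I]}\varphi^\s(B^{|I|}(x))$. For a set of words $\G$ let $\Phi(\G)=\sum_{I\in\G}\Phi(I)$, so that $Z_n=\Phi(\L(n))$.

\begin{prop}\label{prop:uniq}
Let $A\in\bigcap_L\U_L$, $S\subset\{1,\dots,d\}$ and $\s_0\in(0,\infty)^S$, the other weights being zero. There are a constant $C_*$ and a neighborhood of $(A,\s_0)$ in $C^\alpha\times(0,\infty)^S$ such that, for $(B,\s)$ in it, the potential $\Phi^\s_B$ has a unique equilibrium state and its pressure $P$ satisfies $e^{nP}\le Z_n\le C_*e^{nP}$ for all $n$.
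\end{prop}

\begin{proof}
We shrink the neighborhood finitely many times, and all constants are uniform on it.

\medskip\noindent\textbf{Step 1.} Irregular segments carry little weight.

Let $\delta>0$ be a lower bound for $s_t$, $t\in S$, and define $\ep$ by $e^{3\ep}=\rho^\delta$. Let $P_0$ be the pressure of $\Phi_A^{\s_0}$. Put $\Phi^*(I)=\prod_t\|B^{\wedge t}(I)\|^{s_t}$. By Lemma \ref{lem:cyl}, we have $\Phi^*(\L(j_0))<e^{j_0(P_0+\ep)}$ at $(A,\s_0)$ for some $j_0$. This persists nearby, and submultiplicativity gives
\[
\Phi^*(\L(j))\le Ce^{j(P_0+\ep)}\qquad\text{for all }j.
\]
Let $p=\max(P,P_0-\ep)\le P_0+\ep$. Put $z_n=Z_ne^{-np}$, $z_0=1$, and $z_n^*=\max_{j\le n}z_j$.

For each word $I$ choose $x_I\in[I]$ attaining $\Phi(I)$. For $D\ge1$, call $I$ \emph{$D$-good} if $(x_I,|I|)$ satisfies \eqref{nocancel} for all $B^{\wedge t}$, $t\in S$, and \emph{$D$-bad} otherwise. If $I$ is $D$-bad, then for some $j\ge1$ it splits into a prefix or suffix $I'$ of length $j$ and a remainder $I''$ with
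\[
\Phi(I)\le(D\rho^j)^{-\delta}\,\Phi^*(I')\,\Phi(I'').
\]
Summing over all such words,
\begin{equation}\label{bad}
e^{-np}\,\Phi(\{D\text{-bad words of length }n\})\le CD^{-\delta}\sum_{j=1}^ne^{-\ep j}z_{n-j}\le C_1D^{-\delta}z^*_n.
\end{equation}

\medskip\noindent\textbf{Step 2.} We bound $z_n$.

Choose $D$ with $C_1D^{-\delta}\le1/2$. By Lemma \ref{lem:reg}, Theorem \ref{A} applies to any two $D$-good words. If $z_n=z_n^*$, then by \eqref{bad} the good words carry at least half of $Z_n$. Gluing them in pairs gives $z_{2n+k}\ge c_1z_n^2$, where we may take $c_1\le1$. It follows that
\[
z^*_{2n+k}\ge c_1(z_n^*)^2\qquad\text{for every }n.
\]
If $c_1z_n^*>1$ for some $n$, iterating this inequality shows that $z^*_n$ grows exponentially. That is impossible, since $p\ge P$. So $z_n\le C_*:=1/c_1$ for all $n$.

Fix $n$ with $e^{n\ep}>2C_*$. Near $(A,\s_0)$ we have $Z_n\ge e^{nP_0}/2>C_*e^{n(P_0-\ep)}$. This rules out $p=P_0-\ep$. Hence $p=P$, and $e^{nP}\le Z_n\le C_*e^{nP}$.

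\medskip\noindent\textbf{Step 3.} We prove uniqueness.

An equilibrium state $\nu$ satisfies $nP\le\sum_{I\in\L(n)}\nu[I]\log(\Phi(I)/\nu[I])$. Let $\G\subset\L(n)$ have measure $\gamma\ge1/2$. Jensen's inequality, applied on $\G$ and on its complement, gives
\[
nP\le\log2+\gamma\log\Phi(\G)+(1-\gamma)\log(C_*e^{nP}).
\]
Thus $\Phi(\G)\ge e^{nP}/(4C_*)$. By \eqref{bad}, there is a uniform $D'$ such that the $D'$-good words of $\G$ still have weight at least $e^{nP}/(8C_*)$. Let $c',k'$ be the constants of Theorem \ref{A} for $D'$-good words.

Suppose that $\nu\ne\nu'$ are ergodic equilibrium states. Take $E,E',m_0$ from Lemma \ref{lem:sep}, with $\eta=1/2$. For $0<j<n$, glue the $D'$-good words of the form $z_{[-j,0)}$, $z\in E$, to the $D'$-good words of the form $z'_{[0,n-j)}$, $z'\in E'$. We obtain a subset of $\L(n+k')$ of weight at least $ce^{nP}$.

The subsets obtained from $j$ and from $j'\ge j+k'+m_0$ are disjoint. Indeed, in a common word, the block $[j+k',j')$ would be both a prefix of some $z'_{[0,n-j)}$ and a suffix of some $z_{[-j',0)}$. Hence $Z_{n+k'}\ge cne^{nP}$ for large $n$, contradicting Step 2.
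\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Part (1) is contained in Proposition \ref{prop:uniq}. For (2), let $A\in\bigcap_L\U_L$. Since $\Delta_\delta$ is compact, finitely many of the neighborhoods in the proposition cover $\mathcal N\times\Delta_\delta$, for some neighborhood $\mathcal N$ of $A$. Let $\mathcal O_\delta$ be the union of these sets $\mathcal N$.

On $\mathcal O_\delta\times\Delta_\delta$, the pressure is a locally uniform limit of the continuous functions $\frac1n\log Z_n$, so it is continuous. The rest is as in \cite{Par20}. The quantity $h(\mu)+\sum_ts_t\lambda(B^{\wedge t},\mu)$ is upper semi-continuous in $(B,\s,\mu)$. So a limit of equilibrium states is an equilibrium state for the limiting potential, and uniqueness gives continuity.
\end{proof}

\section{Finiteness of ergodic equilibrium states}

We prove Theorem \ref{C} in three stages. First we encode a H\"older cocycle by a locally constant cocycle of operators. These act on a simple version of the anisotropic spaces used for transfer operators \cite{GL06}. Next we show that distinct equilibrium states cannot be related to each other in a cycle. This is analogous to the uniqueness within a homoclinic class in \cite{BCS22}. Finally, a compactness argument bounds the size of any family without cycles.

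Call an ergodic measure \emph{simple} if its top exponent has multiplicity one for every $A_i$. It suffices to show that there are finitely many simple ergodic equilibrium states. Indeed, let $\nu$ be an ergodic equilibrium state, and let $r_i$ be the multiplicity of its top exponent for $A_i$. Replace $A_i$ by $A_i^{\wedge r_i}$ and $s_i$ by $s_i/r_i$. The new potential is pointwise no larger than the old one, and it has the same average with respect to $\nu$. So $\nu$ is a simple equilibrium state for it. There are only finitely many choices of $(r_i)$.

\subsection{A locally constant model}
Let $B$ be an $\alpha$-H\"older cocycle. Extend it to an $\alpha$-H\"older matrix function on $\Omega=\Omega^-\times\Omega^+$ that vanishes whenever $z_0z_1$ is not admissible. For a word $I$ let $Q_I(x,y)=B^{|I|}(x.Iy)$, and let $q(I)$ be the $\alpha$-H\"older norm of $Q_I$. Telescoping shows that
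\[
q(I)\le C\max_j\|B(I_{[0,j)})\|_\Omega\,\|B(I_{[j+1,|I|)})\|_\Omega .
\]
By Lemma \ref{lem:cyl}, for $\nu$ ergodic on $\Sigma$ and $\nu$-a.e.\ $z$,
\begin{equation}\label{qgrowth}
\log q(z_{[j,k)})\le(k-j)\lambda(B,\nu)+o(|j|+|k|).
\end{equation}

Let $\beta=\alpha/2$. Let $Y$ be the Banach space of $\beta$-H\"older covector-valued functions on $\Omega^-$, and let $X=C^\beta(\Omega^+,Y^*)$. Define $M_I(y)\colon Y\to Y$ and $T_I\colon X\to X$ by
\[
(M_I(y)\phi)(x)=\phi(xI)\,Q_I(x,y),\qquad(T_IF)(y)=F(Iy)\circ M_I(y).
\]
Then $T_{IJ}=T_JT_I$, and $T_I=0$ unless $I$ is admissible. Since $\min(a^\alpha,b^\alpha)\le a^\beta b^\beta$, the operator-valued map $y\mapsto M_I(y)$ has $\beta$-H\"older norm at most $Cq(I)$. Hence
\[
\|T_I\|\le Cq(I).
\]
For $z\in\Sigma$ define $\iota_z\colon\R^d\to X$ and $\pi_z\colon X\to\R^d$ by
\[
(\iota_zv)(y)(\phi)=\phi(z^-)v,\qquad w\,\pi_zF=F(z^+)(w)\quad\text{for constant covectors }w.
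\]
These maps are bounded and norm-continuous in $z$, and
\begin{equation}\label{coef}
\pi_{f^nz}\,T_{z_{[0,n)}}\,\iota_z=B^n(z).
\end{equation}
Thus $\|T_{z_{[0,n)}}\|$ has the same exponent as $\|B^n(z)\|$ for every ergodic measure.

\begin{lem}\label{lem:cut}
If $z\in\Sigma$ reads $I$ on $[-|I|,0)$ and $J$ on $[0,|J|)$, then
\[
\|T_J(\Id-\iota_z\pi_z)T_I\|\le C\theta^{\beta\min(|I|,|J|)}q(I)q(J).
\]
\end{lem}

\begin{proof}
Let $G=T_IF$, and let $\Pi\colon Y\to Y$ send $\phi$ to the constant $\phi(z^-)$. The value of $T_J(\Id-\iota_z\pi_z)G$ at $y$ is
\[
\big(G(Jy)-G(z^+)\big)\circ M_J(y)+F(Iz^+)\circ M_I(z^+)(\Id-\Pi)M_J(y).
\]
The function $y\mapsto G(Jy)-G(z^+)$ has norm at most $2\theta^{\beta|J|}\|G\|$. Also, the function $x\mapsto\phi(xI)-\phi(z^-)$ has norm at most $2\theta^{\beta|I|}\|\phi\|$, so $\|M_I(z^+)(\Id-\Pi)\|\le C\theta^{\beta|I|}q(I)$.
\end{proof}

For $u\in X$ and $w\in X^*$, let $uw$ be the operator $F\mapsto w(F)u$.

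\begin{lem}\label{lem:rankone}
Let $\nu$ be ergodic, with simple top exponent for $B$. There are measurable maps $u\colon\Sigma\to X$ and $w\colon\Sigma\to X^*$ with separable ranges, and a real function $b$ with $\log|b|$ bounded and $\int\log|b|\,d\nu=\lambda(B,\nu)$, with the following properties. Put $b_n=\prod_{0\le j<n}b\circ f^j$. For $\nu$-a.e.\ $z$,
\[
w(z)(u(z))=1,\qquad T_{z_0}u(z)=b(z)u(fz),\qquad\Big\|\frac{T_{z_{[0,n)}}}{b_n(z)}-u(f^nz)w(z)\Big\|\to0.
\]
\end{lem}

\begin{proof}
Let $e(z)$ be a unit vector in the top Oseledets line, and write $B(z)e(z)=b(z)e(fz)$. Let $e^*(z)$ be the covector that equals $1$ on $e(z)$ and vanishes on the other Oseledets spaces. Fix a typical $z$. A subscript $j$ will denote evaluation at $f^jz$. Put $T_{j,k}=T_{z_{[j,k)}}$ and $b_{j,k}=b_{k-j}(f^jz)$.

By \eqref{qgrowth} and the Oseledets--Pesin estimates, $\|e^*_j\|$ and $q(z_{[j,k)})/|b_{j,k}|$ are at most $e^{o(|j|+|k|)}$, and for some $\gamma>0$
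\begin{equation}\label{pesin}
\big\|B^{k-j}(f^jz)/b_{j,k}-e_ke_j^*\big\|\le e^{-\gamma(k-j)+o(|j|+|k|)}.
\end{equation}
Let $u_{j,k}=T_{j,k}\iota_je_j/b_{j,k}$ and $w_{j,k}=e_k^*\pi_kT_{j,k}/b_{j,k}$. For $i<j<k$, \eqref{coef} gives
\begin{align*}
u_{i,k}-u_{j,k}&=T_{j,k}(\Id-\iota_j\pi_j)T_{i,j}\,\iota_ie_i/b_{i,k},\\
w_{i,k}-w_{i,j}&=e_k^*\pi_k\,T_{j,k}(\Id-\iota_j\pi_j)T_{i,j}/b_{i,k}.
\end{align*}
By Lemma \ref{lem:cut}, both have norm at most $\theta^{\beta\min(j-i,k-j)}e^{o(|i|+|k|)}$. Apply this along a sequence of lengths whose successive ratios lie in $[2,4]$. It follows that the limits
\[
u(f^kz)=\lim_{j\to-\infty}u_{j,k},\qquad w(f^jz)=\lim_{k\to\infty}w_{j,k}
\]
exist, with errors at most $e^{-c(k-j)+o(|j|+|k|)}$. The first two identities follow from \eqref{coef} and the definitions.

For the third, let $j=\lfloor n/3\rfloor$ and $k=2j$. By Lemma \ref{lem:cut}, inserting $\iota_k\pi_k$ and $\iota_j\pi_j$ between the factors of $T_{k,n}T_{j,k}T_{0,j}/b_{0,n}$ causes an exponentially small error. By \eqref{coef} and \eqref{pesin}, the result is exponentially close to $u_{k,n}w_{0,j}$.
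\end{proof}

\subsection{Cycles of equilibrium states}
Apply the construction to each $A_i$. This gives operators $T_{i,I}$ on spaces $X_i$, and functions $q_i$. The weight $\Psi(I)=\prod_i\|T_{i,I}\|^{s_i}$ is submultiplicative. By the variational principle, it has the same pressure $P$ as the potential in Theorem \ref{C}. For a set of words $\G$, put
\[
\mathfrak m(\G)=\sum_{I\in\G}\Psi(I)e^{-P|I|}.
\]
Let $u=(u_i)$ and $w=(w_i)$ be tuples of nonzero vectors and functionals. A word $I$ is \emph{$\ep$-near} $(u,w)$ if there are scalars $\gamma_i\ne0$ with $\|T_{i,I}/\gamma_i-u_iw_i\|<\ep$ for all $i$. For small $\ep$, the weight $\Psi(I)$ is then comparable to $\prod_i|\gamma_i|^{s_i}$.

\begin{lem}\label{lem:kraft}
If $w_i(u_i)\ne0$ for all $i$, then there are $\ep,C>0$ such that $\mathfrak m(\G)\le C$ for every prefix-free set $\G$ of words that are $\ep$-near $(u,w)$.
\end{lem}

\begin{proof}
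An operator close enough to $u_iw_i$ preserves the cone
\[
\{F:2\|u_i\|\,|w_i(F)|\ge|w_i(u_i)|\,\|F\|\},
\]
and on this cone it multiplies $|w_i(F)|$ by at least $|w_i(u_i)|/2$. Hence $\Psi(I_1\cdots I_r)\ge c^r\prod_j\Psi(I_j)$ for all $I_j\in\G$. In particular, these concatenations are admissible. They are distinct because $\G$ is prefix-free.

If $c\,\mathfrak m(\G)>1$, then $c\sum_{I\in\G}\Psi(I)e^{-P'|I|}>1$ for some $P'>P$. So the sum of $\Psi(I)e^{-P'|I|}$ over all words diverges, which contradicts the definition of $P$.
\end{proof}

For a simple ergodic measure $\nu$, let $u(z)$ and $w(z)$ now be the tuples given by Lemma \ref{lem:rankone}. Let $\mathsf U(\nu)$ and $\mathsf W(\nu)$ be the supports of their distributions.

\begin{lem}\label{lem:mass}
Let $\nu$ be a simple ergodic equilibrium state. Let $u\in\mathsf U(\nu)$ and $w\in\mathsf W(\nu)$ have nonzero entries, and let $\ep>0$. There is $\eta>0$ with the following property. If $\nu(E)>1-\eta$, let $\G_n$ be the set of words $z_{[0,n)}$, with $z,f^nz\in E$, that are $\ep$-near $(u,w)$. Then $\sum_{n\le M}\mathfrak m(\G_n)\ge cM$ for some $c>0$ and all large $M$.
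\end{lem}

\begin{proof}
Let $\nu_n(z)$ be the conditional probability of the cylinder $[z_{[0,n)}]$ given $z^-$. Then $\int-\log\nu_1\,d\nu=h(\nu)$. So the function $g=\sum_is_i\log|b_i|-\log\nu_1-P$ has integral zero. Its Birkhoff sums satisfy
\begin{equation}\label{birk}
e^{S_ng(z)}=e^{-nP}\prod_i|b_{i,n}(z)|^{s_i}\big/\nu_n(z).
\end{equation}
We first show that $g$ is a coboundary.

Take $(u^0,w^0)$ in the support of the joint distribution of $(u(z),w(z))$. Then $w_i^0(u_i^0)=1$, and Lemma \ref{lem:kraft} provides some $\ep_0$. By Lemma \ref{lem:rankone} and Egorov's theorem, there are a set $R$ of positive measure and $n_0$ such that $z_{[0,n)}$ is $\ep_0$-near $(u^0,w^0)$, with $\gamma_i=b_{i,n}(z)$, whenever $z,f^nz\in R$ and $n\ge n_0$.

For $H>0$, consider the words $I$ that are $\ep_0$-near $(u^0,w^0)$ and satisfy $\Psi(I)e^{-P|I|}>H\nu[I]$. Those that are minimal for the prefix order form a prefix-free set. By Lemma \ref{lem:kraft}, the union of their cylinders has measure at most $C/H$. Furthermore, $\nu[z_{[0,n)}]/\nu_n(z)$ is a nonnegative supermartingale, so it is bounded in $n$ almost surely. By \eqref{birk},
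\[
G(z)=\sup\{S_ng(z):n\ge0,\ f^nz\in R\}
\]
is finite almost everywhere on $R$, and hence almost everywhere.

The function $D=G-G\circ f-g$ is nonnegative. Since $G\ge0$ on $R$, we have $S_nD(z)\le G(z)-S_ng(z)=o(n)$ along the visits of $z$ to $R$. By the ergodic theorem, $D=0$. Thus $g=G-G\circ f$.

We may assume that $\ep$ is small. Choose sets $E_1,E_2$ of positive measure on which $G$ is bounded, such that $w(z)$ is very close to $w$ on $E_1$, $u(z)$ is very close to $u$ on $E_2$, and the convergence in Lemma \ref{lem:rankone} is uniform on $E_1$. Let $\eta=\min(\nu(E_1),\nu(E_2))/2$, and put $F_n=(E\cap E_1)\cap f^{-n}(E\cap E_2)$.

For large $n$ and $z\in F_n$, the word $I=z_{[0,n)}$ belongs to $\G_n$. Since $S_ng(z)$ is bounded there, \eqref{birk} gives $\nu_n(z)\le C\Psi(I)e^{-nP}$. Conditioning on the past and summing over $I$, we get $\nu(F_n)\le C\,\mathfrak m(\G_n)$. By ergodicity, $\frac1M\sum_{n\le M}\nu(F_n)$ has a positive limit.
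\end{proof}

For simple ergodic measures, write $\nu\to\nu'$ if there are $u\in\mathsf U(\nu)$, $w\in\mathsf W(\nu')$ and a possibly empty word $K$ with $w_i(T_{i,K}u_i)\ne0$ for all $i$.

\begin{prop}\label{prop:cycle}
There is no cycle $\nu_1\to\dots\to\nu_r\to\nu_1$ of $r\ge2$ distinct simple ergodic equilibrium states.
\end{prop}

\begin{proof}
Let $u^j$, $K_j$, $w^{j+1}$ realize $\nu_j\to\nu_{j+1}$, with indices modulo $r$. Put $u'=(T_{i,K_r}u^r_i)_i$. Then $w_i^1(u'_i)\ne0$, so Lemma \ref{lem:kraft} applies to $(u',w^1)$ with some $\ep_0$. Suppose that $\ep$ is small and that each $I_j$ is $\ep$-near $(u^j,w^j)$. Multiplying the rank one approximations, we see that
\[
I_1K_1I_2K_2\cdots I_rK_r
\]
is $\ep_0$-near $(u',w^1)$, and that its weight is comparable to $\prod_j\Psi(I_j)$.

Fix $I_3,\dots,I_r$; such words exist by Lemma \ref{lem:mass}. Let $I_1$ and $I_2$ range over the words of length at most $M$ that Lemma \ref{lem:mass} provides for $\nu_1$ and $\nu_2$, using the sets $E$ and $E'$ of Lemma \ref{lem:sep}. As in Step 3 of Proposition \ref{prop:uniq}, each resulting word comes from at most $m_0+|K_1|$ pairs $(I_1,I_2)$. So the resulting words have total mass at least $cM^2$.

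However, they have at most $2M$ different lengths, and words of equal length form a prefix-free set. By Lemma \ref{lem:kraft}, their total mass is at most $CM$. This is a contradiction for large $M$.
\end{proof}

\subsection{Proof of Theorem \ref{C}}
Suppose that there are infinitely many simple ergodic equilibrium states. Take a sequence of distinct ones converging to a measure $\mu$. The entropy and each $\lambda(A_i,\cdot)$ are upper semi-continuous, and their weighted sum equals $P$ along the sequence and is at most $P$ at $\mu$. So each of them converges to its value at $\mu$. Put $\lambda(\cdot)=\sum_i\lambda(A_i,\cdot)$.

Let $\mathbf X$ be the projective tensor product of the $X_i$, and let $\mathbf T_I=\bigotimes_iT_{i,I}$. Let $I=I'I''$ be admissible, with $|I'|=|I''|=N$. By Lemma \ref{lem:cut}, there is a finite rank operator $\mathbf R_I$ with
\[
\|\mathbf T_I-\mathbf R_I\|\le\eta(I):=C\theta^{\beta N}\prod_iq_i(I')q_i(I'').
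\]
By \eqref{qgrowth}, the ergodic decomposition and bounded convergence,
\[
\limsup_{N\to\infty}\frac1{2N}\int\log\eta(z_{[0,2N)})\,d\mu\le\lambda(\mu)+\frac\beta2\log\theta.
\]
So we can fix $N$ such that
\begin{equation}\label{ess}
\int\log\big(10\,\eta(z_{[0,2N)})\big)\,d\nu<2N\lambda(\nu)
\end{equation}
holds for $\nu=\mu$. It then holds for all but finitely many terms $\nu$ of the sequence.

Take any $M$ of these terms. By Proposition \ref{prop:cycle}, we can number them $\nu_1,\dots,\nu_M$ so that $\nu_j\not\to\nu_l$ whenever $j<l$. Let $V_0=0$. Let $V_l\subset\mathbf X$ be the closed span of the vectors $\mathbf T_K(\bigotimes_iu_i)$, over all words $K$ and all $u\in\mathsf U(\nu_j)$ with $j\le l$. These subspaces are nested and invariant under every $\mathbf T_I$.

For $\nu_l$-a.e.\ $z$, the vector $\bigotimes_iu_i(z)$ lies in $V_l$, and the functional $\bigotimes_iw_i(z)$ vanishes on $V_{l-1}$. By Lemma \ref{lem:rankone} and recurrence, the operator cocycle induced on $V_l/V_{l-1}$ has exponent at least $\lambda(\nu_l)$. By Kingman's theorem,
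\[
\int\log\|\mathbf T_{z_{[0,2N)}}\|_{V_l/V_{l-1}}\,d\nu_l\ge2N\lambda(\nu_l).
\]
Comparing with \eqref{ess}, we find $I_l\in\L(2N)$ and $F_l\in V_l$ with
\[
\|F_l\|\le1,\qquad\operatorname{dist}(\mathbf T_{I_l}F_l,V_{l-1})>10\,\eta(I_l).
\]

If $j<l$ and $I_j=I_l=I$, then $\mathbf T_IF_j\in V_{l-1}$, so $\|\mathbf R_IF_l-\mathbf R_IF_j\|>8\eta(I)$. The image of the unit ball under $\mathbf R_I$ is totally bounded. Hence the number of $l$ with $I_l=I$ is bounded in terms of $I$ alone. Since $\L(2N)$ is finite, this bounds $M$, which is a contradiction. \qed

\begin{rem}\label{rem:many}
For every $q\ge2$, there is an $\alpha$-H\"older $\SL_2(\R)$-cocycle whose norm potential has exactly $q$ ergodic equilibrium states. Work on the full $q$-shift, take $\lambda>\max(q,\theta^{-\alpha})$, and start from the constant cocycle $\operatorname{diag}(\lambda,\lambda^{-1})$. Consider a maximal run of one symbol, of length $n\le\infty$. At its first and last letters, when these exist, multiply on the right and on the left, respectively, by
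\[
\begin{pmatrix}1&\lambda^{-n}\\0&1\end{pmatrix}\qquad\text{and}\qquad\begin{pmatrix}0&-1\\1&0\end{pmatrix}\begin{pmatrix}1&0\\-\lambda^{-n}&1\end{pmatrix}.
\]
The result is $\alpha$-H\"older, and its product along a finite run is $\left(\begin{smallmatrix}1&0\\\lambda^n&1\end{smallmatrix}\right)$.

For an ergodic measure not supported on a fixed point, the runs meeting $[0,n)$ almost surely have length $o(n)$. So its exponent is $0$. The $q$ fixed points have exponent $\log\lambda>\log q$, and their Dirac masses are therefore exactly the ergodic equilibrium states. A continuous cocycle with an isolated Lyapunov exponent was constructed earlier by Bochi \cite{Boc25}.
\end{rem}

\end{document}
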